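\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{theo}{Theorem}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\cp}{\mathbf{P}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\hh}{\mathfrak{h}}

\title{Surface automorphisms, plane cubics and the halting problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that no algorithm decides whether a complex rational surface has an automorphism of positive entropy, or whether it has any non-trivial automorphism. This holds already for blowups of the plane at a fixed number of distinct points, all but three of which lie on a smooth cubic. The idea is to make Cremona transformations that fix the cubic move the three remaining points according to the rules of a counter machine, and then to show that the resulting surfaces have no other isomorphisms.
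\end{abstract}

\maketitle

\section*{Introduction}

Which blowups of the complex projective plane $\cp^2$ carry an automorphism of infinite order? The question goes back to Coble. Its dynamical form asks for the blowups that carry an automorphism of positive entropy, and by now there are many examples. Bedford and Kim \cite{bk} and McMullen \cite{mcm} found infinite sequences of them. Diller \cite{dil} showed how to construct them from finite `orbit data' by means of the group law on a cubic curve, and Uehara \cite{ueh} extended that method to determine all the entropies that occur. There are classification theorems too. Harbourne \cite{har} described the automorphisms in lattice terms when the points lie on an irreducible cubic, and Cantat and Dolgachev \cite{cd} classified the surfaces whose automorphism groups are as large as the Picard lattice permits.

One would like to have a criterion that applies to every finite set of points. We show that there is no effective one.

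\begin{theo}\label{main1}
Let $S\subset\N$ be recursively enumerable. There exist affine coordinates on $\cp^2$ and a finite set $P\subset\cp^2$, all but two of whose points lie on a smooth cubic, such that the blowup $X_n$ of $\cp^2$ at $P$ and at the further point $(2^n,0)$ has the following properties.
\begin{itemize}
\item If $n\notin S$, then $\Aut(X_n)$ is trivial.
\item If $n\in S$, then $\Aut(X_n)$ is infinite cyclic, and its generator has positive entropy.
\end{itemize}
Hence no algorithm decides, given finitely many distinct points in $\cp^2$, whether their blowup has an automorphism of positive entropy. The same is true for automorphisms of infinite order and for non-trivial automorphisms.
\end{theo}

For the last assertions, take $S$ to be non-recursive. The coordinates of the points in $P$ generate a finitely generated field, in which one can compute exactly, and the algorithm is only required to accept points with coordinates in this field. We choose the points to be very general in a certain family, so the field is transcendental over $\Q$. We do not know whether the theorem holds over a number field.

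Poonen \cite{po1} proved that one cannot decide whether some automorphism of a variety sends a given point into a given subvariety. He asked \cite[Question 12.1]{po2} whether one can decide if a variety has any non-trivial automorphism. Theorem \ref{main1} gives a negative answer for smooth complex projective surfaces. The proof also shows that the least positive entropy of an automorphism of $X_n$ need not be bounded by any computable function of $n\in S$, although the Picard number is constant.

The underlying fact is that rational surfaces can imitate the iteration of a \emph{Collatz map}. By this we mean a map $T:\Z\to\Z$ of the form
$$
T(dk+\rho)=\lambda_\rho k+\mu_\rho,\qquad k\in\Z,\quad 0\leq\rho<d,
$$
where $d\geq1$, $\lambda_\rho\neq0$ and $\mu_\rho$ are integers.

\begin{theo}\label{main2}
For any Collatz map $T$, there exist affine coordinates on $\cp^2$ and a finite set $P$, all but two of whose points lie on a smooth cubic, such that the blowups $X(m)$ of $\cp^2$ at $P$ and at the further point $(m,0)$, $m\in\Z$, satisfy the following.
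\begin{enumerate}
\item $X(m)\cong X(m')$ if and only if the forward orbits of $m$ and $m'$ meet.
\item If the forward orbit of $m$ is infinite, then $\Aut(X(m))$ is trivial.
\item If it ends in a cycle $\mathcal O$, then $\Aut(X(m))\cong\Z$. The entropy of a generator is comparable to $\sum_{k\in\mathcal O}(1+|k|)$.
\end{enumerate}
\end{theo}

Here `comparable' means that the ratio lies between positive constants that depend only on $T$. For instance, taking $T(2k)=k$ and $T(2k+1)=3k+2$, we find that the $3x+1$ conjecture holds if and only if the surfaces $X(1),X(2),X(3),\dots$ are all isomorphic.

We deduce both theorems from a realization theorem in the spirit of \cite{dil}, with the following in place of orbit data. A \emph{counter graph} is a finite directed graph $G$ in which each edge is labeled either by a vector $k\in\Z^2$ or by one of the symbols `test 1' and `test 2'. Its \emph{configuration graph} $\hat G$ has vertices $(v,n)$, where $v$ is a vertex of $G$ and $n=(n_1,n_2)\in\Z^2$. An edge from $v$ to $v'$ labeled $k$ gives an edge from $(v,n)$ to $(v',n+k)$ for every $n$. An edge labeled `test $i$' gives an edge from $(v,n)$ to $(v',n)$ whenever $n_i=0$. Paths may cross edges in either direction, and a path is \emph{reduced} if it does not backtrack.

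\begin{theo}\label{main3}
Let $G$ be a counter graph. There exist a finite subset $P_0$ of a smooth cubic, points $z(v)\in\cp^2$ indexed by the vertices of $G$, and affine parametrizations $m_1,m_2:\C\to\cp^2$ of two lines, with the following properties. For each vertex $(v,n)$ of $\hat G$, the points
$$
P_0,\quad z(v),\quad m_1(n_1),\quad m_2(n_2)
$$
are distinct. If $X(v,n)$ denotes their blowup, then isomorphisms $X(v,n)\to X(v',n')$ correspond bijectively, and compatibly with composition, to reduced paths in $\hat G$ from $(v,n)$ to $(v',n')$. The entropy of the automorphism given by a closed path is comparable, with constants depending only on $G$, to the length of its cyclic reduction.
\end{theo}

Thus $\Aut(X(v,n))$ is the fundamental group of $\hat G$ at $(v,n)$. If $G$ has one vertex and two loops labeled $(1,0)$ and $(0,1)$, this group is free of infinite rank. A rational surface whose automorphism group is discrete and not finitely generated was recently constructed by Dinh, Oguiso, Yu and Zhou \cite{doyz}, following examples of other kinds by Lesieutre \cite{les} and by Dinh and Oguiso \cite{do}. We borrow from this line of work the idea of blowing up points in order to replace an automorphism group by a stabilizer.

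There are two difficulties. The stabilizer has to be computed exactly, and blowing up a rational surface can create automorphisms that were not there before. We deal with the first by showing that a point that disobeys the counter graph never returns. We deal with the second by a degeneration argument (Theorem \ref{rigid}), which may be regarded as a relative version of the theorem that a very general blowup of $\cp^2$ at many points has no automorphisms \cite{hir}. The transformations we use are classical, and our treatment of them owes much to Blanc's study \cite{bla} of the group that fixes a cubic pointwise. The passage from machines to Collatz maps is due to Minsky \cite{min} and Conway \cite{con}.

In \S1 we describe the de Jonqui\`eres transformations that fix a cubic. In \S2 we determine the automorphisms they generate on a blowup at points of the cubic, and in \S3 we consider what happens when points are moved off the cubic. \S4 contains the proof of Theorem \ref{main3}, and \S5 the proofs of Theorems \ref{main2} and \ref{main1}.

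\section{De Jonqui\`eres transformations fixing a cubic}

Throughout the paper, $C\subset\cp^2$ is a smooth cubic with $j$-invariant different from $0$ and $1728$. Every automorphism of $C$ therefore acts on $\Pic^0(C)$ by $\pm1$. We write $\hh\in\Pic(C)$ for the class of a line section and $\sim$ for linear equivalence. Proper transforms of $C$ are also denoted by $C$. On a blowup of $\cp^2$, we let $\ell$ be the class of a line, $e_p$ the class of the total exceptional divisor over $p$, and $K$ the canonical class. If every point blown up lies on $C$, then $C$ is anticanonical and we have the restriction homomorphism
$$
r:\Z\ell\oplus\bigoplus\Z e_p\to\Pic(C),\qquad r(\ell)=\hh,\quad r(e_p)=p.
$$
`Very general' means outside a countable union of proper subvarieties.

\subsection{Formulas}
Fix a point $p\in C$, called the \emph{center}, and coordinates $[x_0:x_1:y]$ in which $p=[0:0:1]$. Then $C$ is defined by
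$$
F=A_1y^2+A_2y+A_3,
$$
where $A_i$ is a form of degree $i$ in $x_0,x_1$. Let $\Delta=A_2^2-4A_1A_3$. The blowup of $\cp^2$ at $p$ is ruled by the lines through $p$. We call the line containing a given point its \emph{level}, and we identify levels with points $x=[x_0:x_1]\in\cp^1$.

For $N\geq3$, let $V_N$ be the space of pairs $(a,b)$ of forms in $x_0,x_1$ with degrees $N$ and $N-2$. A non-zero pair defines a Cremona transformation $f=f_{a,b}$ that preserves levels:
\begin{equation}\label{formula}
y\mapsto y'=\frac{(a-bA_2)y-2bA_3}{2bA_1y+a+bA_2}.
\end{equation}
The matrix of \eqref{formula} has the form $aI+bJ$, where $J^2=\Delta I$. On each level, the eigenvectors of $J$ correspond exactly to the points of $C$. So $f$ fixes $C$ pointwise, and $f^{-1}=f_{a,-b}$. The determinant is $a^2-b^2\Delta$, and we say that $f$ is \emph{regular} at the levels where it does not vanish. We can rewrite \eqref{formula} as
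\begin{equation}\label{ratio}
\frac ba=\frac{y-y'}{B},\qquad B=2A_1yy'+A_2(y+y')+2A_3.
\end{equation}
Two consequences will be used repeatedly.
\begin{itemize}
\item Suppose $z,z'\in\cp^2\setminus C$ have the same level $x$. Then $f(z)=z'$ amounts to a single linear condition on $(a(x),b(x))$. Since $B^2-\Delta(y-y')^2=4F(z)F(z')$, any non-zero solution makes $f$ regular at $x$.
\item Suppose $q\in C\setminus\{p\}$, and that its level $x$ is not tangent to $C$ at $q$. If $b(x)=0\neq a(x)$, then $Df(q)$ is the identity. If $a(x)=0\neq b(x)$, then $Df(q)$ is the reflection that fixes $T_qC$ and reverses the line $pq$.
\end{itemize}

\subsection{Indeterminacy}
The restrictions of $x_0,x_1$ to $C$ define sections of $\hh-p$. The form $\eta=2A_1y+A_2$ satisfies $\eta^2=\Delta$ on $C$, so it defines a section of $2(\hh-p)$. The map $(a,b)\mapsto a+b\eta$ is injective, and by comparing dimensions we get
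$$
V_N\cong H^0(C,N(\hh-p)).
$$
Let $D^\pm$ be the divisor of $a\pm b\eta$. Each has degree $2N$, and their points come in pairs $d^\pm$ with $d^++d^-+p\sim\hh$.

\begin{prop}\label{lift}
Suppose that $p$ and the points of $D^+$ and $D^-$ are all distinct. Then $f$ lifts to an isomorphism from the blowup of $\{p\}\cup D^+$ to the blowup of $\{p\}\cup D^-$. Moreover $f^*(\ell-e_p)=\ell-e_p$, and
$$
f^*\ell=\ell+v,\qquad v:=N(\ell-e_p)-\sum_{d\in D^+}e_d.
$$
\end{prop}

\begin{proof}
The determinant $a^2-b^2\Delta=(a+b\eta)(a-b\eta)$ has $2N$ simple roots. At each of them, $f$ is an elementary transformation of the ruled surface, centered at the common zero of the numerator and denominator in \eqref{formula}. On $C$ these equal $y(a+b\eta)$ and $a+b\eta$, so the common zero is the point of $D^+$. The same holds for $f^{-1}$ and $D^-$. This gives the isomorphism. In homogeneous coordinates, \eqref{formula} has degree $N+1$ and is linear in $y$, which gives the formula for $f^*\ell$.
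\end{proof}

\section{Automorphisms from de Jonqui\`eres transformations}

A single transformation $f$ as above need not lift to an automorphism. We show in this section that commutators of such transformations do, and that in general they account for all the automorphisms that fix $C$ pointwise.

Let $\calA$ be a finite set of \emph{letters}. For each $j\in\calA$, choose a center $p_j$ and a pair $(a_j,b_j)\in V_N$, and let $f_j$, $\eta_j$, $D_j^\pm$ be as in \S1. Call the $f_j$ \emph{independent} if every integer relation in $\Pic(C)$ among $\hh$, the centers and the points of the $D_j^+$ is an integer combination of the relations
\begin{equation}\label{relation}
\sum_{d\in D_j^+}d\sim N(\hh-p_j).
\end{equation}
In this case the centers and the points of all the $D_j^\pm$ are distinct, since a coincidence would be another relation.

A word $\omega$ in the letters determines a Cremona transformation $f_\omega$ as follows. Read $\omega$ from left to right, applying $f_j$ at the first, third, \dots\ occurrence of $j$ and $f_j^{-1}$ at the second, fourth, \dots\ occurrence. We say that $\omega$ is \emph{even} if each letter occurs an even number of times, and \emph{reduced} if consecutive letters are different. Reversing an even word inverts $f_\omega$.

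\begin{thm}\label{words}
Suppose the $f_j$ are independent, and let $Y$ be the blowup of $\cp^2$ at the centers and the points of the $D_j^+$. Then $\omega\mapsto f_\omega$ is a bijection from even reduced words to automorphisms of $Y$ that fix $C$ pointwise. If $\omega$ is reduced of length $L$, then
\begin{equation}\label{degree}
(N-1)^L\leq\deg f_\omega\leq(N+1)^L.
\end{equation}
\end{thm}

\begin{proof}
For $\nu\in\{+,-\}^{\calA}$, let $Y_\nu$ be the blowup at the centers and the points of the $D_j^{\nu_j}$. Since $f_j$ fixes $C$ pointwise, Proposition \ref{lift} shows that $f_j^{\nu_j}$ lifts to an isomorphism $F_j$ from $Y_\nu$ to the surface with the $j$th sign changed. In particular, even words give automorphisms of $Y$.

On each $Y_\nu$, let $v_j=F_j^*\ell-\ell$. Independence implies that the $v_j$ form a basis for $\ker r$. Now let $\phi:Y_\nu\to Y_{\nu'}$ be any isomorphism that is the identity on $C$, and put $H=\phi^*\ell$. Then $r(H)=\hh$, so
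$$
H=\ell+\sum c_jv_j,\qquad \deg\phi=H\cdot\ell=1+N\sum c_j.
$$
Here $c_j=H\cdot e_d\geq0$ for $d\in D_j^{\nu_j}$, because $H$ is nef. If all $c_j$ vanish, then $\phi$ is linear, hence the identity, and $\nu'=\nu$. Otherwise $H\cdot\ell>1$, and the equation
$$
1=H^2=H\cdot\ell+\sum c_j\,(H\cdot v_j)
$$
shows that $H\cdot v_j<0$ for some $j$. Thus $\deg(\phi\circ F_j^{-1})=H\cdot(\ell+v_j)<\deg\phi$. By induction, $\phi$ is a composition of maps $F_j$. We may cancel consecutive equal letters, and if $\nu'=\nu$ the word is even.

The upper bound in \eqref{degree} is clear. For the lower bound, note that $F_j^*v_j=-v_j$ and $F_j^*v_k=v_k+Nv_j$ for $k\neq j$. So applying $F_j^*$ to $\ell+\sum c_kv_k$ replaces $c_j$ by
$$
1-c_j+N\sum_{k\neq j}c_k
$$
and leaves the other coefficients alone. Start with $\ell$ and pull back along a reduced word. After one step the largest coefficient is $1$. Inductively, the coefficient changed last is the largest, and each further step multiplies the largest coefficient by at least $N-1$. This proves \eqref{degree}. In particular no non-empty reduced word gives the identity, and injectivity follows.
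\end{proof}

\section{Moving points off the cubic}

When some of the points blown up lie off $C$, an automorphism has no evident reason to preserve $C$. The next theorem will let us force it to do so, provided that the points can be moved back onto $C$ in a family.

We need the following standard fact (\cite[\S7]{br}; see also \cite{reid}). Let $\calX$ be a smooth proper family of surfaces over a disk, and let $R$ be a $(-2)$-curve in the central fiber $X_0$ that does not extend to the nearby fibers. After shrinking the disk, one can flop $R$. The result is a smooth proper family that agrees with $\calX$ outside $R$ and again has central fiber $X_0$. The identification of $H^2(X_t,\Z)$ with $H^2(X_0,\Z)$ changes by the reflection $H\mapsto H+(H\cdot R)R$.

\begin{thm}\label{rigid}
Let $\calX,\calX'$ be families over a disk, each obtained from the product with $\cp^2$ by successively blowing up $n=2m+10$ sections, where $m\geq1$. Suppose that in both central fibers, the $i$th point blown up is the point $c_i$ of (the proper transform of) $C$. Suppose further that
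\begin{itemize}
\item $\ker r$ is contained in the span of $\ell,e_1,\dots,e_m$; and
\item $\ker r$ contains a class with positive self-intersection.
\end{itemize}
Let $w$ be an isometry of $\Z\ell\oplus\bigoplus\Z e_i$. If for a sequence of non-zero $t\to0$ there are isomorphisms $\phi_t:X_t\to X_t'$ with $\phi_t^*=w$, then $we_i=e_i$ for all $i>m$.
\end{thm}

\begin{proof}
The main point is to find an automorphism $\theta$ of $C$ such that
\begin{equation}\label{period}
r\circ w=\theta_*\circ r.
\end{equation}
In what follows, $t$ belongs to the given sequence. Note that $wK=K$.

The class $H=w\ell$ is nef on $X_t$, with $H^2=1$ and $H\cdot K=-3$. By Riemann--Roch it is effective on $X_0$. If it is not nef there, then $H\cdot R<0$ for some irreducible curve $R\subset X_0$ with $R^2<0$. We have $R\neq C$ because $H\cdot C=3$. Since $C$ is anticanonical, $R$ is either a $(-1)$-curve or a $(-2)$-curve disjoint from $C$. It cannot extend to the nearby fibers, since $H$ is nef on $X_t$. As $(-1)$-curves always extend, $R$ is a $(-2)$-curve, and we flop it.

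This composes $w$ with the reflection in $R$, which does not change $r\circ w$. It decreases the degree of $H$ with respect to a fixed ample class on $X_0$. That degree stays positive, because the reflection preserves the positive cone. So the process stops, and in proving \eqref{period} we may assume that $H$ is nef on $X_0$.

By Kawamata--Viehweg vanishing and the equality $\chi(K+H)=0$, all cohomology of $K+H$ on $X_0$ vanishes. Hence $H^i(X_0,H)\cong H^i(C,r(H))$ for all $i$, giving $h^0=3$ and $h^1=0$. Line bundles on $X_0$ extend to the family, because the fibers are rational, and we see that the three sections of $H$ extend too. They define a holomorphic map $\pi$ to $\cp^2$ from a neighborhood of $C\subset X_0$ in $\calX$. Its restriction to $C$ is the embedding $\iota$ given by $r(w\ell)$. On $X_t$ we have
$$
\pi=L_t\circ\pi_t'\circ\phi_t,
$$
where $\pi_t':X_t'\to\cp^2$ is the blowdown and $L_t\in\Aut(\cp^2)$.

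The class $we_i$ has Euler characteristic $1$, and $h^2=0$ on $X_0$ because $(K-we_i)\cdot H<0$. So it is effective on all fibers near $X_0$, and the corresponding line bundle on $\calX$ has a section that is not identically zero on $X_0$. Since $H$ is nef and $H\cdot we_i=0<H\cdot C$, the section is not identically zero on $C$. Thus it has a single zero on $C$, namely the point $\hat c_i\sim r(we_i)$. By Hurwitz's theorem, $\hat c_i$ is a limit of zeros in $X_t$. The map $\pi_t'\circ\phi_t$ sends those zeros to the image $c_i(t)\in\cp^2$ of the $i$th point blown up in $X_t'$. In summary,
$$
c_i(t)\to c_i,\qquad L_t(c_i(t))\to\iota(\hat c_i).
$$

The image of $r$ has rank at least $m+11$. It is generated by $\hh$ and the $c_i$, and also by $r(w\ell)$ and the $\hat c_i$. So each of the lists $(c_i)$ and $(\hat c_i)$ contains at least $m+10$ distinct points. It follows that a line contains $c_i$ for at most $m+3$ indices $i$, and similarly for $\iota(\hat c_i)$. Rescale the matrices $L_t$ and pass to a subsequence converging to a matrix $L\neq0$. If $L$ were singular, then for each $i$, either $c_i$ would lie in its kernel or $\iota(\hat c_i)$ would lie in its image. This would give $n\leq2m+6$. So $L$ is invertible, and $L(c_i)=\iota(\hat c_i)$ for all $i$. The cubics $L(C)$ and $\iota(C)$ have ten common points and therefore coincide. Now $\theta=\iota^{-1}\circ L$ satisfies \eqref{period}.

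We return to the original $w$. By \eqref{period}, it preserves $\Lambda=(\ker r)\otimes\Q\subset K^\perp$, and it acts on $K^\perp/\Lambda$ by a sign. Since $\Lambda$ contains a class with positive self-intersection, $\Lambda\cap\Lambda^\perp=0$. Hence $w$ acts by the same sign on $K^\perp\cap\Lambda^\perp$. For $i>m$, this subspace contains $e_i+K/K^2$. Thus $we_i$ is either $e_i$ or $-e_i-2K/K^2$. The second class is not integral, because $K^2=9-n\leq-3$.
\end{proof}

\section{Realizing counter graphs}

We now fix a counter graph $G$ and prove Theorem \ref{main3}. One point off the cubic will record a vertex of $G$, and two others will record the values of the counters.

\subsection{Realizations}
Let $\calA$ consist of six letters $\alpha_i,\beta_i,\tau_i$, $i=1,2$, together with two letters $\gamma_e,\delta_e$ for each edge $e$ of $G$. To $e$ we assign the even reduced word
$$
\omega_e=\gamma_e\,I_e\,\delta_e\gamma_e\delta_e,\qquad
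I_e=\begin{cases}
(\alpha_1\beta_1)^{2k_1}(\alpha_2\beta_2)^{2k_2}&\text{if $e$ is labeled $(k_1,k_2)$,}\\
\tau_i\alpha_i\tau_i\alpha_i&\text{if $e$ is labeled `test $i$'.}
\end{cases}
$$
A negative power of $\alpha_i\beta_i$ means the corresponding positive power of $\beta_i\alpha_i$.

Let $\Theta$ be the graph obtained by subdividing each edge $e$ into a path whose edges spell $\omega_e$. At any vertex of $\Theta$, the incident edges carry different letters. So a path in $\Theta$ is determined by its initial vertex and its word, and it is reduced exactly when its word is. For a path starting at a vertex of $G$, the parity of the number of $j$-edges depends only on the endpoint. We orient each $j$-edge from its even end to its odd end.

Fix centers $p_j\in C$, $j\in\calA$, that together with $\hh$ are linearly independent in $\Pic(C)$. Then no three centers are collinear, and no line joining two of them is tangent to $C$. Let $U$ be the complement in $\cp^2$ of $C$ and all these lines. Levels for the center $p_j$ will be called $j$-levels. Set
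$$
k_0=3+\#\{\text{vertices of }\Theta\},\qquad N=2k_0+16.
$$

Write $q_i=p_{\tau_i}$, and let $M_i$ be the exceptional curve over $q_i$. Give $M_i$ the coordinate $s$ in which the tangent direction to $C$ is $\infty$, and the directions toward $p_{\alpha_i}$ and $p_{\beta_i}$ are $0$ and $1/4$. We use $s$ also as a coordinate on the set of $\tau_i$-levels.

A \emph{realization} of $G$ consists of a number $c\in\C^*$, pairs $(a_j,b_j)\in V_N$ for $j\in\calA$, and points $z(v)\in U$ for the vertices $v$ of $\Theta$, subject to the following conditions.
\begin{itemize}
\item[(R1)] For $j\neq\tau_i$, at the $j$-level of $q_i$ we have $a_j=0\neq b_j$ if $j\in\{\alpha_i,\beta_i\}$, and $b_j=0\neq a_j$ otherwise.
\item[(R2)] The $\tau_i$-levels $s=\pm c$ differ from the line $q_1q_2$, and at both of them $b_{\tau_i}=0\neq a_{\tau_i}$.
\item[(R3)] For each $j$-edge from $v$ to $v'$, the map $f_j$ is regular at the $j$-level of $z(v)$, and $f_j(z(v))=z(v')$.
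\item[(R4)] For $j=\gamma_e$ or $\delta_e$, the two $j$-edges lie at different $j$-levels.
\end{itemize}
We call the $j$-levels that appear in (R1)--(R3) \emph{constrained}. There are at most $k_0$ of them for each $j$. Let $m_i(n)\in M_i$ be the point $s=c+n$. The \emph{marked points} are the $z(v)$ and the $m_i(n)$, $n\in\Z$.

By (R1) and \S1.1, the transformations $f_{\alpha_i}^{\pm1}$ and $f_{\beta_i}^{\pm1}$ act on $M_i$ by $s\mapsto-s$ and $s\mapsto\frac12-s$. All other letters except $\tau_i$ act trivially on $M_i$. So if $e$ is labeled $k$, then $f_{\omega_e}$ sends $m_i(n)$ to $m_i(n+k_i)$. By (R2), $f_{\tau_i}$ fixes the points $s=\pm c$ of $M_i$. So if $e$ is labeled `test $i$', then $f_{\omega_e}$ fixes $m_i(0)$ and acts trivially on $M_{3-i}$. Together with (R3), this gives

\begin{prop}\label{legal}
If $\omega$ is the word of a path in $\hat G$ from $(v,n)$ to $(v',n')$, then $f_\omega$ sends $z(v),m_1(n_1),m_2(n_2)$ to $z(v'),m_1(n_1'),m_2(n_2')$.
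\end{prop}

The rest of the argument consists in specializing the realization in three different ways. The next result allows us to combine the conclusions.

\begin{prop}\label{irreducible}
The realizations of $G$ form a non-empty irreducible variety $\calR$. For a very general one, the following hold.
\begin{enumerate}
\item For $v\neq v'$, the points $z(v)$ and $z(v')$ have the same $j$-level only if $v$ and $v'$ are joined by a $j$-edge. In particular $z(v)\neq z(v')$.
\item The $\tau_i$-levels $\pm(c+n)$, $n\in\Z$, are distinct. They contain none of the points $z(v)$ and no center other than $q_i$.
\end{enumerate}
\end{prop}

\begin{proof}
We first construct one realization with these properties. Choose general points $z(v)$ for the vertices of $G$. To a $j$-edge of $\Theta$ that meets such a vertex $v$, assign the line through $p_j$ and $z(v)$. To every other $j$-edge, assign a general line through $p_j$. Place each remaining vertex at the intersection of the lines assigned to its two edges. Each $\omega_e$ has length at least four. It follows that non-adjacent vertices give a general pair of points in $\cp^2$, while the ends of a $j$-edge give a general pair of points on a general line through $p_j$. This gives (1), and a very general $c$ gives (2). The constrained $j$-levels are now distinct, so we can find $(a_j,b_j)$ by interpolation.

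For irreducibility, we list the data in a different order. First choose $c$, the pairs for the six letters $\alpha_i,\beta_i,\tau_i$ subject to (R1) and (R2), and the points $z(v)$ for the vertices of $G$. Then consider an edge $e$ of $G$, subdivided as
\begin{equation}\label{edge}
v\overset{\gamma_e}{\text{------}}v_1\overset{I_e}{\text{------}}v_2\overset{\delta_e}{\text{------}}v_3\overset{\gamma_e}{\text{------}}v_4\overset{\delta_e}{\text{------}}v'.
\end{equation}
Choose $z(v_1)$ on the $\gamma_e$-level of $z(v)$. This determines all points up to $z(v_2)$. Choose $z(v_3)$ on the $\delta_e$-level of $z(v_2)$. Then $z(v_4)$ is the intersection of the $\gamma_e$-level of $z(v_3)$ with the $\delta_e$-level of $z(v')$. Finally, by (R4), the pair for each of $\gamma_e,\delta_e$ is subject to four independent linear conditions. Every step passes to an open subset of a bundle with irreducible fibers, so $\calR$ is smooth and irreducible. Properties (1) and (2) amount to countably many non-empty open conditions on it.
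\end{proof}

\begin{prop}\label{independent}
For a very general realization, the $f_j$ are independent.
\end{prop}

\begin{proof}
Fix a realization and a letter $j$. Let $W\subset V_N$ consist of the pairs whose value at each constrained $j$-level is a multiple of the value of $(a_j,b_j)$. Replacing $(a_j,b_j)$ by a general member of $W$ gives another realization. If $Q$ is a form of degree $k_0$ that vanishes exactly at the constrained levels, then $W$ contains both $Q\cdot V_{N-k_0}$ and $(a_j,b_j)$. So as a linear system on $C$, it has no base points and it maps $C$ birationally onto its image. By the uniform position theorem \cite[III.1]{acgh}, its general divisor consists of $2N$ distinct points, and their monodromy group is the full symmetric group.

A relation that holds at a very general point of $\calR$ holds identically nearby, and hence so do its images under monodromy. Suppose that two points $d,d'\in D_j^+$ have different coefficients in such a relation. Transposing them and subtracting, we get $k(d-d')\sim0$ for some $k\neq0$. By monodromy this holds for all pairs in $D_j^+$. Together with \eqref{relation}, it leaves only finitely many possibilities for $D_j^+$, whereas $\dim W>1$. So the coefficients are constant on each $D_j^+$. After subtracting multiples of \eqref{relation}, we are left with a relation among $\hh$ and the centers, which must be trivial.
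\end{proof}

\subsection{Points that leave the graph}
Here is the converse to Proposition \ref{legal}. We regard the marked points as points of the surface $Y$ in Theorem \ref{words}.

\begin{thm}\label{escape}
The following hold for a very general realization and every even reduced word $\omega$.
\begin{enumerate}
\item If $v$ is a vertex of $G$ and $f_\omega(z(v))$ is a marked point, then $\omega$ is the word of a path in $\Theta$ starting at $v$.
\item Suppose $\omega$ is the word of a path in $G$ and $f_\omega(m_i(n))$ is a marked point. If the $i$th counter starts at $n$ and is updated along the path, then it vanishes at every edge labeled `test $i$'.
\end{enumerate}
\end{thm}

\begin{proof}
Fix $\omega=j_1\cdots j_L$ and a starting point $z(v)$ or $m_i(n)$ for which the conclusion fails. We will construct a family of realizations, depending on $t\in\C$, in which the marked points stay fixed but the image of the starting point moves.

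Take a realization satisfying (1) and (2) of Proposition \ref{irreducible}, and apply the letters of $\omega$ one at a time to the starting point. In the first case, let $j_k$ be the first letter that does not continue a path in $\Theta$. In the second, let $j_k$ be the first letter $\tau_i$ in the first test of the $i$th counter that fails. It is applied to a point $s=\pm(c+n')$ of $M_i$ with $n'\neq0$. In both cases, the earlier letters are applied at constrained levels. The letter $j_k$ is applied at a point off $C$, whose level $x_*$ is not constrained and contains no other center.

For each $j$, choose an affine coordinate $x$ on the set of $j$-levels so that the constrained levels are finite, as is $x_*$ when $j=j_k$. Choose polynomials $a_j^0\not\equiv0$ and $b_j^0$ of degree at most $k_0$ that agree with $a_j,b_j$ at the constrained levels, and such that $a_{j_k}^0(x_*)\neq0$. Let $Q_j$ be a polynomial of degree $k_0+14$ that vanishes exactly at the constrained levels. By our choice of $N$, the pairs
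$$
(a_j^0,\ b_j^0+t\,a_j^0Q_j)
$$
belong to $V_N$. With the same $c$ and $z(v)$, they form a realization for every $t$.

Let $z_\nu(t)$ be the image of the starting point under the first $\nu$ letters, and let $h_\nu$ be its degree as a map from the $t$-line to $\cp^2$. Then $z_{k-1}$ is constant, so $h_{k-1}=0$. Since $Q_{j_k}(x_*)\neq0$ and $z_{k-1}\notin C$, the point $z_k(t)$ traverses the line $x_*$, and $h_k=1$. We claim that $h_{\nu+1}\geq2h_\nu$ for $k\leq\nu<L$.

Suppose inductively that $h_\nu\geq\max(1,2h_{\nu-1})$, and that $z_\nu$ is contained neither in $C$ nor in a line joining two centers. Let $(x(t),y(t))$ be the affine coordinates of $z_\nu(t)$ adapted to the letter $j=j_{\nu+1}$. The projections from $p_{j_\nu}$ and $p_j$ serve as affine coordinates on $\cp^2$, so $h_\nu$ is at most the sum of the degrees of the $j_\nu$-level and the $j$-level of $z_\nu(t)$. The first of these is also the $j_\nu$-level of $z_{\nu-1}(t)$, so it has degree at most $h_{\nu-1}$. Hence
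$$
\deg x\geq h_\nu-h_{\nu-1}\geq h_\nu/2.
$$
Along $x(t)$, the ratio $b/a$ for $f_j^{\pm1}$ is the rational function
$$
R(t)=\pm\left(\frac{b_j^0(x(t))}{a_j^0(x(t))}+t\,Q_j(x(t))\right).
$$
Its degree is at least $(k_0+14)\deg x-1-k_0\deg x=14\deg x-1$. In particular $R^2\Delta(x)\not\equiv1$, so $f_j$ is regular at the level $x(t)$ for general $t$. Let $y'(t)$ be the second coordinate of the image. By \eqref{ratio},
$$
\deg R\leq3\deg x+\deg y+\deg y',
$$
where $\deg y'=0$ if $y'\equiv\infty$. Since $\deg y\leq h_\nu$, we obtain
$$
h_{\nu+1}\geq\deg y'\geq11\deg x-1-h_\nu\geq2h_\nu.
$$
Regularity shows that $z_{\nu+1}$ is not contained in $C$. Nor is it contained in a line: its $j$-level is non-constant, so on a line we would have $h_{\nu+1}=\deg x\leq h_\nu$. This proves the claim.

Thus for general $t$, every letter acts as a local isomorphism along the trajectory, and $z_L(t)$ differs from any prescribed marked point. This is a Zariski open condition on $\calR$, and we have just shown that it is non-empty. There are only countably many words and marked points, so the theorem follows from irreducibility.
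\end{proof}

\subsection{Degenerating to the cubic}
In order to use Theorem \ref{rigid}, we must move the marked points onto $C$ while keeping the points of the $D_j^+$ away from them.

\begin{lem}\label{limit}
Let $q_0\in C$ be a general point. The closure of $\calR$, with $c$ allowed to range over $\cp^1$ and the $z(v)$ over $\cp^2$, contains a point at which
\begin{itemize}
\item $c=\infty$, and $z(v)=q_0$ for all $v$; and
\item none of the sections $a_j+b_j\eta_j$ vanishes at $q_0$, $q_1$ or $q_2$.
\end{itemize}
\end{lem}

\begin{proof}
Fix $o\in U$ and a general $c$. Choose pairs that satisfy (R1) and (R2) and such that, at the $j$-level of $o$, the form $b_j$ vanishes to order two and $a_j\neq0$. We claim that these data, with all $z(v)=o$, lie in the closure of $\calR$.

To see this, keep $c$ and the pairs for $\alpha_i,\beta_i,\tau_i$ fixed, and put $z(v)=o$ for the vertices of $G$. The six corresponding transformations are tangent to the identity at $o$. Given an edge \eqref{edge}, use the $\gamma_e$-level and the $\delta_e$-level as local coordinates centered at $o$. For small $\epsilon\neq0$, the procedure in the proof of Proposition \ref{irreducible} lets us take
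\begin{align*}
z(v_1)&=(0,\epsilon), & z(v_2)&=(O(\epsilon^2),\epsilon'),\\
z(v_3)&=(\epsilon,\epsilon'), & z(v_4)&=(\epsilon,0),
\end{align*}
where $\epsilon'=\epsilon+O(\epsilon^2)$. Condition (R3) requires $f_{\gamma_e}$ to send $o$ to $z(v_1)$ and $z(v_4)$ to $z(v_3)$. The right side of \eqref{ratio} is holomorphic near $(o,o)$ and vanishes on the diagonal. So for some constant $\kappa$, the prescribed values of $b/a$ at the levels $0$ and $\epsilon$ are both $\kappa\epsilon+O(\epsilon^2)$. These values and their divided difference tend to $0$ with $\epsilon$. Hence the two linear conditions converge to $b(0)=b'(0)=0$. The limiting conditions are independent of each other and of the two in (R1), so the spaces of solutions converge as well. The same argument applies to $f_{\delta_e}$, which must send $o$ to $z(v_4)$ and $z(v_2)$ to $z(v_3)$. This proves the claim.

Now let $o\to q_0$ and $c\to\infty$. Take $b_j$ to be the product of its required linear factors with a fixed general form. Take $a_j$ to be fixed and general subject to (R1). In the limit, $b_j=0\neq a_j$ at the level of $q_0$, and (R1) still holds. Since $\eta_j(q_i)\neq0$ for $j\neq\tau_i$, this gives the second assertion except when $j=\tau_i$ and the point is $q_i$. As a point of $C$, the center $q_i$ lies at the $\tau_i$-level $s=\infty$. This is the limit of the levels $\pm c$, so here too $b_j=0\neq a_j$.
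\end{proof}

\subsection{Proof of Theorem \ref{main3}}
Let $X^\circ(v,n)$ be the blowup of $Y$ at $z(v)$, $m_1(n_1)$ and $m_2(n_2)$. It is obtained from $\cp^2$ by blowing up $m=(2N+1)\#\calA+3$ points. Let $X(v,n)$ be its blowup at further points $u_1,\dots,u_{m+10}\in C$. We take the realization and the $u_k$ to be very general, and we consider an isomorphism
$$
\phi:X(v,n)\to X(v',n').
$$

We claim first that $\phi^*e_{u_k}=e_{u_k}$ for all $k$. Let $\mathcal B$ be an irreducible component of the space that parametrizes a realization with reduced divisors $D_j^+$, an ordering of each $D_j^+$, and the points $u_k$. Fix $(v,n)$, $(v',n')$ and an isometry $w$. An isomorphism with $\phi^*=w$ is a Cremona transformation of fixed degree, so the parameters for which one exists form a constructible subset of $\mathcal B$. There are countably many such subsets, and we need only consider those that contain a dense open set.

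The orderings define a finite covering, and $C$ is compact. So the closure of $\mathcal B$ has points lying over the point in Lemma \ref{limit}, with arbitrary $u_k$. Choose these $u_k$ to be linearly independent modulo the subgroup of $\Pic(C)$ generated by $\hh$ and all the other limiting points. Take a holomorphic arc through such a point of the closure, which otherwise lies in the dense open set. Along the arc, blow up the centers, then the points of the $D_j^+$, then the three marked points, and finally the $u_k$.

In the central fiber, all these points lie on the proper transform of $C$. Indeed, $z(v)$ tends to $q_0$, the point $m_i(n_i)$ tends to $M_i\cap C$, and by Lemma \ref{limit} no point of $D_j^+$ tends to $q_0$, $q_1$ or $q_2$. The limiting points are the same for $(v,n)$ and $(v',n')$. For distinct letters $j,j'$, the class $v_j+v_{j'}$ of \S2 lies in $\ker r$ and has self-intersection $2N^2-4N>0$. So Theorem \ref{rigid} applies and proves the claim.

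It follows that $\phi$ descends to an isomorphism $X^\circ(v,n)\to X^\circ(v',n')$ that fixes $u_1$. There are only countably many isomorphisms between these surfaces, because an automorphism that acts trivially on the Picard group is linear and fixes four centers in general position. Each isomorphism that is not the identity on $C$ fixes only finitely many points of $C$. Choosing $u_1$ outside the resulting countable set, we conclude that $\phi$ fixes $C$ pointwise.

On $X^\circ(v,n)$, the only effective divisor in the class $K+C$ is the sum of the exceptional curves over the three marked points. So $\phi$ descends further, to an automorphism of $Y$ that carries one triple of marked points onto the other. By Theorem \ref{words}, $\phi=f_\omega$ for a unique even reduced word $\omega$.

By Theorem \ref{escape}(1), $\omega$ is the word of a path in $\Theta$ from $v$ to some vertex $v''$. Since $z(v'')$ belongs to the second triple and lies on neither $M_i$, we have $v''=v'$. Being reduced, the path comes from a reduced path in $G$. By Theorem \ref{escape}(2), it lifts to a path in $\hat G$ from $(v,n)$ to some $(v',n'')$. Proposition \ref{legal} then shows that $n''=n'$. Conversely, Proposition \ref{legal} and Theorem \ref{words} show that distinct reduced paths from $(v,n)$ to $(v',n')$ give distinct isomorphisms, since each $f_\omega$ fixes the $u_k$. This establishes the bijection.

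By the theorems of Gromov \cite{gro} and Yomdin \cite{yom}, the entropy of an automorphism $\phi$ is $\lim\frac1k\log\deg\phi^k$. Replacing a closed path by its cyclic reduction conjugates the automorphism, so we may assume that all powers of its word are reduced. If the word has length $L$, then \eqref{degree} shows that the entropy lies between $L\log(N-1)$ and $L\log(N+1)$. The number $L$ is comparable to the length of the path.

It remains to present $X(v,n)$ as a blowup at distinct points. Apply the quadratic transformation with points of indeterminacy $q_1,q_2,u_1$. It sends $C$ to a smooth cubic and $M_1,M_2$ to lines. By Propositions \ref{irreducible} and \ref{independent} and the choice of the $u_k$, none of the other points blown up lies on the proper transform of one of its three exceptional lines. Those three lines are contracted to points of the new cubic. Hence in the new plane, the points blown up are distinct, and only the three marked points lie off the cubic. \qed

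\section{Collatz maps}

What remains is to choose the counter graph.

\begin{proof}[Proof of Theorem \ref{main2}]
Let $G$ have a vertex $o$ and, for each residue $0\leq\rho<d$, a circuit
$$
o\xrightarrow{\ \text{test }2\ }\bullet\xrightarrow{\ (-\rho,0)\ }B_\rho\xrightarrow{\ \text{test }1\ }\bullet\xrightarrow{\ (0,\mu_\rho)\ }E_\rho\xrightarrow{\ \text{test }2\ }o.
$$
Attach a loop labeled $(-d,\lambda_\rho)$ at $B_\rho$ and a loop labeled $(1,-1)$ at $E_\rho$.

Suppose $m=dk+\rho$, and start from $(o,(m,0))$. We reach $B_\rho$ with counters $(dk,0)$. Going $k$ times around the loop gives $(0,\lambda_\rho k)$, and we reach $E_\rho$ with counters $(0,T(m))$. Going $T(m)$ times around the second loop, we can return to $(o,(T(m),0))$. The length of this path is $5+|k|+|T(m)|$, which is comparable to $1+|T(m)|$.

These are the only connections between vertices over $o$. To see this, note that the loops lift to infinite lines in $\hat G$. A line over $B_\rho$ has at most one vertex with $n_2=0$, because $\lambda_\rho\neq0$, and at most one with $n_1=0$. A line over $E_\rho$ has exactly one of each kind. So if we delete the vertices over $o$, each remaining component is a tree. It is attached to the deleted vertices by at most one initial edge and at most one final edge of a circuit. When both are present, the reduced path between them is one of those just described.

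Consequently, reduced paths between the vertices $(o,(m,0))$ correspond to reduced paths in the graph with vertex set $\Z$ and an edge from each $m$ to $T(m)$. Two integers lie in the same component of this graph exactly when their forward orbits meet. A component is a tree unless it contains a cycle of $T$, in which case it retracts onto that cycle. Now apply Theorem \ref{main3}, with $P=P_0\cup\{z(o),m_2(0)\}$ and affine coordinates in which $m_1(m)=(m,0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
A register machine has finitely many registers with values in $\N$, and a finite program. Each line of the program either increments a register, or tests a register for zero and decrements it if it is positive. The next line is then chosen according to the outcome. There is such a machine that halts on input $n$ exactly when $n\in S$ \cite{min}.

We modify it as follows. Starting with $n$ in the first register and $0$ in the others, the new machine copies $n$ and runs the old program on the copy, incrementing an additional register at each step. If the old program halts, the new one clears all registers but the first and returns to its initial line. So for $n\in S$ the computation is periodic, with period at least the halting time of the old program. For $n\notin S$ the additional register is unbounded.

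Following Conway \cite{con}, assign distinct primes $\pi_1=2,\pi_2,\dots$ to the registers. Assign further distinct primes $\sigma_j$ to the lines other than the initial one, and put $\sigma_0=1$ for the initial line. Encode line $j$ and register values $n_i$ by the integer $\sigma_j\prod\pi_i^{n_i}$. Let $d$ be the product of all these primes. One step of the machine multiplies a code $m$ by a positive rational number that depends only on $m$ mod $d$, and whose denominator divides $\gcd(m,d)$. On residue classes that contain no code, use the multiplier $1$. This defines a Collatz map $T$. The orbit of $2^n$ is periodic if $n\in S$ and infinite otherwise, so Theorem \ref{main2} gives the result with $X_n=X(2^n)$.
\end{proof}

For $n\in S$, Theorem \ref{main2}(3) shows that every non-trivial automorphism of $X_n$ has entropy at least a fixed positive multiple of the halting time on input $n$. A computable upper bound for the entropy of the generator would therefore decide membership in $S$. So when $S$ is not recursive, no such bound exists.

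\begin{thebibliography}{DOYZ}

\bibitem[ACGH]{acgh} E. Arbarello, M. Cornalba, P. Griffiths and J. Harris, \emph{Geometry of algebraic curves, I}, Springer, 1985.

\bibitem[BK]{bk} E. Bedford and K. Kim, \emph{Dynamics of rational surface automorphisms: linear fractional recurrences}, J. Geom. Anal. 19 (2009), 553--583.

\bibitem[Bl]{bla} J. Blanc, \emph{On the inertia group of elliptic curves in the Cremona group of the plane}, Michigan Math. J. 56 (2008), 315--330.

\bibitem[BR]{br} D. Burns and M. Rapoport, \emph{On the Torelli problem for k\"ahlerian K3 surfaces}, Ann. Sci. \'Ecole Norm. Sup. 8 (1975), 235--273.

\bibitem[CD]{cd} S. Cantat and I. Dolgachev, \emph{Rational surfaces with a large group of automorphisms}, J. Amer. Math. Soc. 25 (2012), 863--905.

\bibitem[Co]{con} J. H. Conway, \emph{Unpredictable iterations}, Proceedings of the Number Theory Conference (Boulder, 1972), 49--52.

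\bibitem[Di]{dil} J. Diller, \emph{Cremona transformations, surface automorphisms, and plane cubics}, with an appendix by I. Dolgachev, Michigan Math. J. 60 (2011), 409--440.

\bibitem[DO]{do} T.-C. Dinh and K. Oguiso, \emph{A surface with discrete and nonfinitely generated automorphism group}, Duke Math. J. 168 (2019), 941--966.

\bibitem[DOYZ]{doyz} T.-C. Dinh, K. Oguiso, X. Yu and Q. Zhou, \emph{A rational surface with discrete and non-finitely generated automorphism group}, arXiv:2609.40045.

\bibitem[Gr]{gro} M. Gromov, \emph{On the entropy of holomorphic maps}, Enseign. Math. 49 (2003), 217--235.

\bibitem[Ha]{har} B. Harbourne, \emph{Blowings-up of $\cp^2$ and their blowings-down}, Duke Math. J. 52 (1985), 129--148.

\bibitem[Hi]{hir} A. Hirschowitz, \emph{Sym\'etries des surfaces rationnelles g\'en\'eriques}, Math. Ann. 281 (1988), 255--261.

\bibitem[Le]{les} J. Lesieutre, \emph{A projective variety with discrete, non-finitely generated automorphism group}, Invent. Math. 212 (2018), 189--211.

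\bibitem[Mc]{mcm} C. T. McMullen, \emph{Dynamics on blowups of the projective plane}, Publ. Math. Inst. Hautes \'Etudes Sci. 105 (2007), 49--89.

\bibitem[Mi]{min} M. Minsky, \emph{Computation: finite and infinite machines}, Prentice-Hall, 1967.

\bibitem[Po1]{po1} B. Poonen, \emph{Automorphisms mapping a point into a subvariety}, J. Algebraic Geom. 20 (2011), 785--794.

\bibitem[Po2]{po2} B. Poonen, \emph{Undecidable problems: a sampler}, arXiv:1204.0299.

\bibitem[Re]{reid} M. Reid, \emph{Minimal models of canonical 3-folds}, Adv. Stud. Pure Math. 1 (1983), 131--180.

\bibitem[Ue]{ueh} T. Uehara, \emph{Rational surface automorphisms with positive entropy}, Ann. Inst. Fourier 66 (2016), 377--432.

\bibitem[Yo]{yom} Y. Yomdin, \emph{Volume growth and entropy}, Israel J. Math. 57 (1987), 285--300.

\end{thebibliography}

\end{document}
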